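\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

{\theoremstyle{definition}\newtheorem{definition}{Definition}
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

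\begin{center}
{\boldmath\LARGE\bf A II$_1$ factor with a sofic and a non-sofic Cartan subalgebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We exhibit a II$_1$ factor with two Cartan subalgebras, both with trivial 2-cocycle, such that the first equivalence relation is sofic and the second is not. So there is a non-sofic II$_1$ equivalence relation whose von Neumann algebra is Connes embeddable, and the converse of a theorem of Elek and Lippner fails. The two Cartan subalgebras differ by a Fourier transform. The obstruction to soficity is the irrationality of $\sqrt2$.
\end{abstract}

\section{Introduction and statement of the main results}

A countable group is sofic if it can be approximated by permutations, and hyperlinear if it can be approximated by unitary matrices in the normalized Hilbert--Schmidt norm. Sofic groups are hyperlinear \cite{ES05}, and whether the two notions agree is one of the basic questions of the subject (see \cite{Pe08}). Elek and Lippner \cite{EL10} extended soficity to probability measure preserving (p.m.p.)\ equivalence relations $\cR$. They proved that if $\cR$ is sofic, then its von Neumann algebra $\rL(\cR)$ is Connes embeddable, i.e.\ embeds into a tracial ultraproduct of matrix algebras. In the formulation of P\u{a}unescu \cite{Pa11}, soficity asks for an embedding under which the Cartan subalgebra becomes diagonal and the full group consists of permutation matrices. The question then reads as follows: if $\rL(\cR)$ has any embedding at all, does it have one of this special form?

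For a long time no object was known that fails either approximation property. Non-embeddable II$_1$ factors were obtained in \cite{JNVWY20}. Non-sofic equivalence relations came with the refutation of the Aldous--Lyons conjecture in \cite{BCLV24,BCV25}, and Manzoor \cite{Ma25} showed that $\rL(\cR)$ need not be embeddable. A non-sofic group was constructed in \cite{OAI26}; for the subsequent work on non-hyperlinear groups, see the references in \cite{CF26}. To the best of our knowledge, none of these results separates the two properties from each other.

In this paper we separate them for equivalence relations. Embeddability depends only on the factor, while soficity refers to a Cartan subalgebra. So it suffices to find one factor with two untwisted Cartan subalgebras, exactly one of which gives a sofic relation.

Factors with non-conjugate Cartan subalgebras go back to Connes and Jones \cite{CJ82}. The examples of \cite{OP08} and \cite{SV11} rest on Pontryagin duality: a countable abelian group that translates a compact abelian group can trade places with the dual of the latter. Keersmaekers and Speelman \cite{KS12} applied this duality to part of the variables and studied the new equivalence relation by lifting it to an affine action on $\R^n$. They found that the two relations can have different fundamental groups. We follow their strategy, with soficity in place of the fundamental group. Our non-sofic relation is the restriction of an affine action on $\R^8$, and the Fourier transform is taken in two of the eight variables.

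To exclude soficity we use two known consequences of property (T). Kun \cite{Ku16} showed that a sofic approximation of a property (T) group is essentially a disjoint union of expanders. Kun and Thom \cite{KT19} showed that the almost automorphisms of such an expander form a finite group (see also \cite{AT26}). We need variants of both results and prove them here. Our own contribution is an arithmetic obstruction. The finite groups turn a rotation by $\sqrt2$ into an exact rotation in the finite model. Four further actions of a property (T) group, along four lines in the plane, then force its angle to be a rational number with square $2$.

The argument uses the Cartan subalgebra in an essential way. It does not produce a hyperlinear group that is not sofic.

\subsection*{Statements of the main results}

The following data are used throughout.

\begin{notation}\label{notation}
Put $\theta=\sqrt2$, $\cO=\Z[\theta]$, $\T=\R/\Z$ and $e(t)=\exp(2\pi\mathrm{i}t)$. The group $Q=\cO^6\rtimes\SL_6(\Z)$ acts on $\R^6$ by affine maps. Let $\cA\cong\Z^{26}$ be the additive group of all maps
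$$a:\R^6\to\T^2:a(b)=vb+z\quad\text{with}\quad v\in\Mat_{2,6}(\cO)\;,\;\;z\in\cO^2\;.$$
Then $Q$ acts on $\cA$ by $q\cdot a=a\circ q^{-1}$, and hence on the dual torus $\widehat{\cA}$. For $k\in\Z^2$ and $b\in\R^6$, define $\chi_{k,b}\in\widehat{\cA}$ by $\chi_{k,b}(a)=e(-k\cdot a(b))$. The formulas
$$q\cdot(b,\chi)=(qb,q\cdot\chi)\quad\text{and}\quad k\cdot(b,\chi)=(b,\chi\,\chi_{k,b})$$
define commuting actions of $Q$ and $\Z^2$ on $\R^6\times\widehat{\cA}$. Divide by the normal subgroup $\Z^6\lhd Q$. We get a continuous p.m.p.\ action of
$$\Lambda=\Z^2\times Q/\Z^6\cong\Z^2\times(\Z^6\rtimes\SL_6(\Z))$$
on the compact manifold $W=(\R^6\times\widehat{\cA})/\Z^6$, equipped with the measure coming from Haar measure. Denote its orbit equivalence relation by $\cR_1$ and put $M=\rL^\infty(W)\rtimes\Lambda$.

Next, let $\cA\rtimes Q$ act on $\R^6\times\T^2$ by
$$a\cdot(b,t)=(b,t+a(b))\quad\text{and}\quad q\cdot(b,t)=(qb,t)\;.$$
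Denote by $\cR_2$ the restriction of the orbit equivalence relation to $X=[0,1)^6\times\T^2$. We identify $X$ with $\T^8$.
\end{notation}

\begin{theorem}\label{main}
In the setting of Notation \ref{notation}, $\cR_1$ and $\cR_2$ are II$_1$ equivalence relations and the following statements hold.
\begin{enumerate}
\item $\cR_1$ is sofic.
\item $\rL(\cR_1)=M\cong\rL(\cR_2)$.
\item $\cR_2$ is not sofic.
\end{enumerate}
In particular, $\cR_2$ is a non-sofic equivalence relation whose von Neumann algebra is Connes embeddable.
\end{theorem}

The three statements are Theorems \ref{sofic}, \ref{cartan} and \ref{nonsofic}. Remark \ref{irs} translates the result into the language of invariant random subgroups.

\section{Preliminaries}

\subsection{Sofic equivalence relations}\label{sec.sofic}

For a p.m.p.\ equivalence relation $\cR$ on $X$, we denote the full group by $[\cR]$ and the canonical unitaries in $\rL(\cR)$ by $u_g$, $g\in[\cR]$.

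\begin{definition}[{\cite{EL10,Pa11}}]\label{def.sofic}
The relation $\cR$ is \textit{sofic} if there are finite sets $\Omega_n$, a free ultrafilter $\omega$ and a trace preserving embedding of $\rL(\cR)$ into the tracial ultraproduct $\prod_\omega\operatorname{B}(\ell^2(\Omega_n))$ such that every $f\in\rL^\infty(X)$ is represented by diagonal matrices $f_n$ and every $u_g$ by permutations $g_n$ of $\Omega_n$.
\end{definition}

We view $f_n$ as a function on $\Omega_n$. If $f$ takes values in a torus, a compact interval or a finite set, we choose $f_n$ with values in the same set. A statement about $i\in\Omega_n$ holds \textit{almost everywhere} if it fails at $o(|\Omega_n|)$ points. We write $f_n\approx f_n'$ if the distance between $f_n$ and $f_n'$ tends to zero uniformly outside a set of $o(|\Omega_n|)$ points. Along $\omega$, we have the following.
\begin{itemize}
\item[(S1)] $(gh)_n=g_nh_n$ almost everywhere.
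\item[(S2)] $(f\circ g)_n\approx f_n\circ g_n$, and $\Phi(f,f')_n\approx\Phi(f_n,f_n')$ if $\Phi$ is continuous.
\item[(S3)] If $m$ takes finitely many values and $g=h^{(r)}$ on each level set $\{m=r\}$, then $g_n(i)=h_n^{(m_n(i))}(i)$ almost everywhere.
\end{itemize}
We only use countably many instances of these statements. After passing to a subsequence, they hold as $n\to\infty$. A diagonal argument then gives \textit{exceptional sets} $E_n$ with $|E_n|=o(|\Omega_n|)$ such that on $\Omega_n\setminus E_n$, each of the exact statements holds for $n$ large and each of the approximate statements holds with an error that tends to zero uniformly.

\subsection{Boundaries and clusters}\label{sec.boundary}

Let $\Gamma$ be a group with a finite generating set $S$. A \textit{relation} is an element of the free group on $S$ that is trivial in $\Gamma$. Suppose that every $s\in S$ is assigned a unitary on $\ell^2(\Omega)$ that is either a permutation of $\Omega$ or a multiplication operator. For finite $U\subset\Omega$, put
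$$\partial U=\sum_{s\in S}\|s1_U-1_U\|^2\;.$$
If all $s$ are permutations, then
$$\partial U=\sum_{s\in S}|sU\sd U|=2\,|\{(s,i)\mid i\in U,\ si\notin U\}|\;,$$
and both $\partial(U\cap V)$ and $\partial(U\setminus V)$ are at most $\partial U+\partial V$.

\begin{definition}
An \textit{almost action} of $\Gamma$ consists of non-empty finite sets $\Omega_n$ and permutations $(s_n)_{s\in S}$ of $\Omega_n$ such that every relation fixes almost every point. A \textit{cluster decomposition} is a sequence of families $\cB_n$ of disjoint non-empty subsets of $\Omega_n$, called clusters, that cover almost all points and satisfy
\begin{itemize}
\item[(C1)] $\max_{C\in\cB_n}\partial C/|C|\to0$,
\item[(C2)] $\partial U\geq\delta|U|$ whenever $U\subset C\in\cB_n$ and $|U|\leq|C|/2$,
\end{itemize}
for some $\delta>0$ that does not depend on $n$.
\end{definition}

By (C2), every subset $U$ of a cluster $C$ satisfies
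\begin{equation}\label{eq.zero-one}
\min(|U|,|C\setminus U|)\leq\delta^{-1}(\partial U+\partial C)\;.
\end{equation}
Let $C_n\in\cB_n$ and let $f_n:C_n\to\R$ be uniformly bounded. Assume that $f_n(s_ni)-f_n(i)\to0$ for all $s\in S$, uniformly outside $o(|C_n|)$ points of $C_n$. Integrating (\ref{eq.zero-one}) over the level sets of $f_n$ gives $\sum_{i\in C_n}|f_n(i)-c_n|=o(|C_n|)$, where $c_n$ is a median of $f_n$. We will say that \textit{almost invariant functions are almost constant on clusters}. The same holds for functions with values in a torus.

\subsection{Some groups with property (T)}

For $d\geq1$, denote by $\Gamma_d$ the group of all integer matrices
$$(\gamma,u,v,z):=\begin{pmatrix}1_d&v&z\\0&\gamma&u\\0&0&1\end{pmatrix}\quad\text{with}\quad\gamma\in\SL_3(\Z)\;.$$
Let $\Gamma_2$ act on $\Z^3=\widehat{\T^3}$ through the action of $\gamma$ on $\T^3$, and put $\Gamma_2^+=\Z^3\rtimes\Gamma_2$.

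\begin{lemma}\label{T}
The groups $\Gamma_d$ and $\Gamma_2^+$ have property (T).
\end{lemma}
\begin{proof}
Recall that $\Z^3\rtimes\SL_3(\Z)$ has property (T), for the standard action and for its dual (see \cite[Chapter 1]{BHV08}). The elements $(1,0,0,z)$ are central in $\Gamma_d$. The quotient by them is the semidirect product of $\SL_3(\Z)$ with $d+1$ such copies of $\Z^3$, so it has property (T). The group $\Gamma_d$ is perfect, and a perfect central extension of a property (T) group has property (T) by \cite[Theorem 1.7.11]{BHV08}. Finally, the pair $(\Gamma_2^+,\Z^3)$ has the relative property (T) and the quotient $\Gamma_2$ has property (T).
\end{proof}

\section{The equivalence relation $\cR_1$ is sofic}

\begin{theorem}\label{sofic}
The action $\Lambda\actson W$ of Notation \ref{notation} is essentially free and $\cR_1$ is sofic.
\end{theorem}

\begin{proof}
The action of $Q/\Z^6$ on the quotient $\T^6$ of $W$ is essentially free. For $k\neq0$ the character $\chi_{k,b}$ is non-trivial, as we see on the constant maps $a=\theta z$, $z\in\Z^2$. So $\Lambda\actson W$ is essentially free.

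For $m\geq1$, let $W_m\subset W$ be the image of $\frac1m\Z^6\times\{\chi\mid\chi^m=1\}$. The uniform measures on the finite sets $W_m$ converge weakly to the measure of $W$. Put $\theta_m=\lfloor m\theta\rfloor/m$. For $q=(u_0+\theta u_1,\gamma)\in Q$ with $u_0,u_1\in\Z^6$, put $q^{(m)}=(u_0+\theta_mu_1,\gamma)$. The map $q\mapsto q^{(m)}$ is a homomorphism into $\Q^6\rtimes\SL_6(\Z)$ that is the identity on $\Z^6$. Therefore
$$q\cdot_m(b,\chi)=(q^{(m)}b,q\cdot\chi)$$
defines an action of $Q/\Z^6$ on $W_m$. For fixed $q$, the distance between $q\cdot_mw$ and $q\cdot w$ tends to zero as $m\to\infty$, uniformly in $w\in W_m$.

Put $\Omega_n=W_{m(n)}\times\{0,\ldots,n-1\}^2$ and define $\varphi_n:\Omega_n\to W$ by $\varphi_n(w,k)=k\cdot w$. Let $\Lambda$ act on $\Omega_n$, with $Q/\Z^6$ acting on the first factor and $\Z^2$ acting on the second by translation modulo $n$. For each $n$, the definition of $\varphi_n$ involves finitely many measure preserving homeomorphisms of $W$, and these commute with $Q/\Z^6$. So if $m(n)$ grows fast enough, the images of the uniform measures under $\varphi_n$ converge to the measure of $W$, and $\varphi_n\circ\lambda\approx\lambda\circ\varphi_n$ for all $\lambda\in\Lambda$. For $\lambda\neq1$, the fixed points of $\lambda$ in $W$ form a closed null set. Hence $\lambda$ fixes $o(|\Omega_n|)$ points of $\Omega_n$.

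It follows that $fu_\lambda\mapsto((f\circ\varphi_n)\lambda)_n$, for $f\in C(W)$ and $\lambda\in\Lambda$, defines a trace preserving $*$-homomorphism from the algebraic crossed product to the ultraproduct. It extends to an embedding of $M$ under which $\rL^\infty(W)$ is diagonal. Every $u_g$ with $g\in[\cR_1]$ is of the form $\sum_\lambda u_\lambda1_{U_\lambda}$ for a partition $(U_\lambda)$ of $W$, so it is represented by permutations.
\end{proof}

\section{$M$ has a Cartan subalgebra with equivalence relation $\cR_2$}

\begin{theorem}\label{cartan}
There is a trace preserving isomorphism $M\cong\rL(\cR_2)$, and $M$ is a II$_1$ factor.
\end{theorem}

The proof is the duality argument of \cite{OP08,SV11,KS12}, carried out over each point $b\in\R^6$.

\begin{proof}
The action $\cA\rtimes Q\actson\R^6\times\T^2$ is essentially free, because a non-trivial $q\in Q$ fixes a null set and a non-zero $a\in\cA$ vanishes on a null set. So $\rL(\cR_2)=pNp$, where
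$$N=\rL^\infty(\R^6\times\T^2)\rtimes(\cA\rtimes Q)$$
and $p\in\rL^\infty(\R^6)$ is the indicator function of $[0,1)^6$.

For $k\in\Z^2$, let $V_k\in N$ be the function $e(k\cdot t)$. The $V_k$ commute with $\rL^\infty(\R^6)$ and with the $u_q$, $q\in Q$. The $u_a$, $a\in\cA$, commute with $\rL^\infty(\R^6)$, and
$$V_ku_aV_k^*=e(k\cdot a(b))\,u_a\quad,\quad u_qu_au_q^*=u_{q\cdot a}\;.$$
The elements $fu_aV_ku_q$, with $f\in\rL^\infty(\R^6)$ of bounded support, span a weakly dense $*$-subalgebra of $N$. The trace of such an element is $\int f$ if $a$, $k$ and $q$ are all trivial, and is zero otherwise.

The same relations and the same formula for the trace hold in
$$N'=\rL^\infty(\R^6\times\widehat{\cA})\rtimes(\Z^2\times Q)\;,$$
if we read $u_a$ as the function $\chi\mapsto\chi(a)$ and $V_k$ as the canonical unitary of $k\in\Z^2$. We get a trace preserving isomorphism $N\cong N'$ that fixes $p$. Since $[0,1)^6\times\widehat{\cA}$ is a fundamental domain for $\Z^6$, we have $pN'p=\rL(\cR_1)=M$.

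The relation $\cR_2$ contains the rotations of $\T^8$ by $\theta\Z^8$, so it is ergodic. Hence $M$ is a II$_1$ factor and $\cR_1$ is ergodic as well.
\end{proof}

\section{The equivalence relation $\cR_2$ is not sofic}

\begin{theorem}\label{nonsofic}
The equivalence relation $\cR_2$ of Notation \ref{notation} is not sofic.
\end{theorem}

We use Theorem \ref{rounding}, which is proved independently in Section \ref{sec.rounding}. We begin with a general lemma. Note that it puts no bound on the integers $\eta_n(s,b)$.

\begin{lemma}\label{integer}
Let $\Gamma$ be a property (T) group with finite generating set $S$ and let $\zeta\in S$. Let $B_n$ be non-empty finite sets. For $s\in S$, let
$$s_n(b,k)=(s_nb,k+\eta_n(s,b))$$
be a permutation of $B_n\times\Z$. Assume that every relation fixes $\{b\}\times\Z$ pointwise for almost every $b\in B_n$, and that there are integers $\tau_n$ with $\zeta_n(b,k)=(b,k+\tau_n)$ for almost every $b\in B_n$. Then $\tau_n=0$ for $n$ large.
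\end{lemma}

\begin{proof}
Choose $L_n$ with $(1+\max|\eta_n|)/L_n\to0$ and put $\Omega_n=B_n\times\{1,\ldots,L_n\}$. Restrict $s_n$ to the points of $\Omega_n$ that it maps into $\Omega_n$, and extend this restriction to a permutation of $\Omega_n$. This gives an almost action. By Theorem \ref{rounding}, it has a cluster decomposition that avoids the points where some $s_n$ was changed and the points where $\zeta_n$ is not the translation by $\tau_n$. Take a cluster $C=C_n$. The boundary of a subset of $C$ is the same in $\Omega_n$ as in $B_n\times\Z$.

Translations of $\Z$ commute with the $s_n$, so $\partial(C+r\tau_n)=\partial C$ for all $r\in\Z$. Put $p(r)=|C\cap(C+r\tau_n)|/|C|$. By (\ref{eq.zero-one}),
$$\min(p(r),1-p(r))\leq3\delta^{-1}\partial C/|C|\quad\text{for all}\;\;r\;.$$
Since $C+\tau_n=\zeta_nC$, we also have $|p(r+1)-p(r)|\leq\partial C/|C|$. As $p(0)=1$, it follows from (C1) that for $n$ large, $p(r)>1/2$ for all $r\geq0$. Because $C$ is finite, this forces $\tau_n=0$.
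\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsofic}.]
Write the points of $X$ as $(x,y,t)\in\T^3\times\T^3\times\T^2$. The group $\Gamma_2$ acts by elements of $[\cR_2]$ through
\begin{equation}\label{eq.main-action}
(\gamma,u,v,z)\cdot(x,y,t)=(\gamma x+\theta u,\;y,\;t+vx+\theta z)\;.
\end{equation}
For $z\in\cO^2$, let $T_z$ be the translation of $t$ by $z$. It belongs to the center of $\Gamma_2$ and is trivial if $z\in\Z^2$.

Let $\ell\in\cO^2$ be one of the four vectors
\begin{equation}\label{eq.lines}
(1,0)\;,\quad(0,1)\;,\quad(1,1)\;,\quad(1,\theta)\;.
\end{equation}
Denote by $\{y\}\in[0,1)^3$ the representative of $y$. For $g=(\gamma,u,v,z)\in\Gamma_1$, define the bounded real function $\phi_g=v\{y\}+\theta z$ on $X$, and define $g^\ell\in[\cR_2]$ by
\begin{equation}\label{eq.line-action}
g^\ell(x,y,t)=(x,\;\gamma y+\theta u,\;t+\phi_g\,\ell)\;.
\end{equation}
Every $g^\ell$ commutes with $\Gamma_2$. For $h=(\gamma',u',v',z')\in\Gamma_1$, put
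$$m_{g,h}=v\bigl(\{\gamma'y+\theta u'\}-\gamma'\{y\}-\theta u'\bigr)\;.$$
This function takes finitely many integer values, and a direct computation gives
\begin{equation}\label{eq.defect}
\phi_g\circ h^\ell+\phi_h=\phi_{gh}+m_{g,h}\quad\text{and}\quad g^\ell h^\ell=T_{r\ell}\,(gh)^\ell\;\;\text{on}\;\;\{m_{g,h}=r\}\;.
\end{equation}
The functions $\phi_g$ and $m_{g,h}$ are $\Gamma_2$-invariant. For $\zeta=(1,0,0,1)\in\Gamma_1$, we have $\phi_\zeta=\theta$ and $\zeta^\ell=T_{\theta\ell}$.

Assume that $\cR_2$ is sofic, and take $\Omega_n$ as in Section \ref{sec.sofic}. The coordinates $x$ and $t$ give maps $x_n:\Omega_n\to\T^3$ and $t_n:\Omega_n\to\T^2$. Choose the exceptional sets $E_n$ for the following countable list: the group law of $\Gamma_2$ on all words, the $x$- and $t$-components of (\ref{eq.main-action}) and (\ref{eq.line-action}), the identities (\ref{eq.defect}), the commutation of the $g^\ell$ with $\Gamma_2$, and the invariance of $\phi_g$ and $m_{g,h}$. Fix a finite generating set $S$ of $\Gamma_2$. By Lemma \ref{T} and Theorem \ref{rounding}, the almost action of $\Gamma_2$ has a cluster decomposition $\cB_n$ that avoids $E_n$.

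The estimates in Steps 1 and 2 are proved for arbitrary sequences of clusters and of maps between them. They are therefore uniform in these choices.

\medskip
\textbf{Step 1:} the almost isomorphisms between clusters form a finite groupoid $\cH_n$.

We let the generators of $\Gamma_2^+=\Z^3\rtimes\Gamma_2$ act on $\ell^2(\Omega_n\times\Omega_n)$. An element $s\in S$ acts by $s_n\times s_n$. A standard basis vector $k\in\Z^3$ acts by multiplication with the function $(i,j)\mapsto e(k\cdot(x_n(i)-x_n(j)))$. Denote the resulting boundary by $\partial^+$. By (\ref{eq.main-action}), the difference $x_n(i)-x_n(j)$ transforms approximately under the linear map $\gamma$. So on $(\Omega_n\setminus E_n)^2$, every relation of $\Gamma_2^+$ acts for $n$ large as multiplication by a function that tends uniformly to $1$.

Let $C,C'\in\cB_n$. By a \textit{partial bijection} $a:C\to C'$ we mean a bijection from a subset of $C$ onto a subset of $C'$, which we identify with its graph. Put
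$$\df(a)=\frac{|C|+|C'|-2|a|+\partial^+a}{|C|}\;.$$
So $\df(a)\to0$ means that $a$ and $a^{-1}$ are defined at almost all points of $C$ and $C'$, and that at almost all points of $C$, the map $a$ commutes with the $s_n$ and approximately preserves $x_n$. This property holds for identity maps and passes to inverses and compositions.

If $a,a':C\to C'$ both have defect tending to zero, the set $U\subset C$ on which they agree satisfies $\partial U\leq\partial^+a+\partial^+a'$. So by (\ref{eq.zero-one}),
\begin{equation}\label{eq.dichotomy}
\min(|U|,|C\setminus U|)=o(|C|)\;.
\end{equation}

Let $K\geq1$ be the constant of Theorem \ref{rounding} for $\Gamma_2^+$ and put $\delta_1=1/(100K)$. We claim that there are $\eps_n\to0$ such that every $a:C\to C'$ with $\df(a)\leq\delta_1$ agrees on at least $0.97\,|C|$ points with some $a'':C\to C'$ satisfying $\df(a'')\leq\eps_n$.

Indeed, Theorem \ref{rounding} gives a partial bijection $a'$ of $\Omega_n$ with $\partial^+a'=o(|C|)$ and $|a\sd a'|\leq0.01\,|C|+o(|C|)$. Put $a''=a'\cap(C\times C')$. We have $|a|\geq0.99\,|C|$ and $|C'|\leq1.01\,|C|$. Hence $|a\cap a''|\geq0.97\,|C|$ for $n$ large, and
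$$\partial^+a''\leq\partial^+a'+\partial C+\partial C'=o(|C|)\;.$$
The domain and the range of $a''$ have boundary at most $\partial^+a''$ and fill more than half of $C$ and $C'$. By (\ref{eq.zero-one}), they fill all but $o(|C|)$ points. This proves the claim.

Call $a$ an \textit{arrow} if $\df(a)\leq\eps_n$. Call two arrows $C\to C'$ equivalent if they agree on more than half of $C$. By (\ref{eq.dichotomy}), this is an equivalence relation for $n$ large. By the claim, every $a$ with $\df(a)\leq\delta_1$ determines a unique equivalence class $[a]$. If $\df(a)\to0$, then $a$ agrees with the arrows in $[a]$ outside $o(|C|)$ points, again by (\ref{eq.dichotomy}). Consequently, for $n$ large, the product $[a'][a]=[a'\circ a]$ is well defined and associative, with identities $[\mathrm{id}_C]$ and inverses $[a^{-1}]$. We obtain a finite groupoid $\cH_n$ with set of objects $\cB_n$.

\medskip
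\textbf{Step 2:} there are homomorphisms $D_n:\cH_n\to\T^2$ such that for all partial bijections $a:C\to C'$ with $\df(a)\to0$,
\begin{equation}\label{eq.displacement}
t_n(ai)-t_n(i)-D_n([a])\to0\quad\text{uniformly outside $o(|C|)$ points of $C$.}
\end{equation}

Let $s=(\gamma,u,v,z)\in S$. At almost all points $i\in C$, we have $as_ni=s_nai$. So by (\ref{eq.main-action}), $t_n(as_ni)-t_n(s_ni)$ is close to
$$t_n(ai)-t_n(i)+v\bigl(x_n(ai)-x_n(i)\bigr)\;,$$
and the last term tends to zero. The function $t_n(ai)-t_n(i)$ is thus almost invariant, and hence almost constant on $C$. Choosing such a constant for one arrow in each class, we get maps $D_n':\cH_n\to\T^2$ that satisfy (\ref{eq.displacement}).

It follows that $D_n'(\alpha')+D_n'(\alpha)-D_n'(\alpha'\alpha)\to0$, uniformly over all composable $\alpha',\alpha\in\cH_n$. Let $\beta(\alpha',\alpha)\in\R^2$ be the lift of this element that is close to $0$. We remove $\beta$ by averaging, as in \cite{Ka82}. The identity
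$$\beta(\alpha',\alpha)+\beta(\alpha'\alpha,\sigma)=\beta(\alpha',\alpha\sigma)+\beta(\alpha,\sigma)$$
holds modulo $\Z^2$, and hence exactly, because all terms are small. Let $\bar\beta(\alpha)$ be the average of $\beta(\alpha,\sigma)$ over all $\sigma\in\cH_n$ for which $\alpha\sigma$ is defined. Averaging the identity over $\sigma$ gives $\beta(\alpha',\alpha)=\bar\beta(\alpha')+\bar\beta(\alpha)-\bar\beta(\alpha'\alpha)$. So $D_n=D_n'-\bar\beta$ is a homomorphism. It satisfies (\ref{eq.displacement}) because $\bar\beta\to0$ uniformly.

\medskip
\textbf{Step 3:} the maps $g^\ell$ permute almost all objects in one connected component $B_n$ of $\cH_n$.

Fix $f=g^\ell$. For $C,C'\in\cB_n$, put $U_{C,C'}=C\cap f_n^{-1}C'$. These sets cover almost all of $\Omega_n$. For $n$ large, $f_n$ commutes with the $s_n$ at every point of every cluster. So $\partial(f_nU_{C,C'})=\partial U_{C,C'}$ and
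$$\sum_{C,C'}\partial U_{C,C'}\leq2\sum_C\partial C=o(|\Omega_n|)\;.$$
By (C2), the sets with $|U_{C,C'}|\leq\frac12\max(|C|,|C'|)$ together contain $o(|\Omega_n|)$ points. Among the remaining pairs, each cluster occurs at most once as $C$ and at most once as $C'$. For such a pair we write $C'=fC$, and we denote by $f|_C:C\to fC$ the restriction of $f_n$ to $U_{C,C'}$. Applying (\ref{eq.zero-one}) in $C$ and in $fC$, and using that $f$ preserves $x$, we get
$$\sum_C|C|\,\df(f|_C)=o(|\Omega_n|)\;.$$

There are only countably many $f$. So we find subfamilies $\cB_n'\subset\cB_n$ that cover almost all of $\Omega_n$ such that for each $f$ and $n$ large, $fC$ is defined for all $C\in\cB_n'$, and $\max_{C\in\cB_n'}\df(f|_C)\to0$. By averaging, there is a connected component of $\cH_n$, with set of objects $B_n$, in which the clusters outside $\cB_n'$ contain a vanishing proportion of the points. Any two clusters in $B_n$ are joined by an arrow, so the ratio of their sizes tends to $1$. Hence $|B_n\setminus\cB_n'|=o(|B_n|)$.

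From now on, ``almost every $C$'' refers to the counting measure on $B_n$. For each $f$, the injective map $C\mapsto fC$ and the morphism $[f|_C]$ are defined for almost every $C\in B_n$, and $fC\in B_n$.

\medskip
\textbf{Step 4:} the translations $T_z$ give vectors $\rho_n(z)\in\R^2$ that depend additively on $z$.

Fix $z\in\cO^2$. Since $T_z$ is central in $\Gamma_2$ and preserves $x$, it restricts to a partial bijection $T_z|_C:C\to C$ with defect tending to zero, for every cluster $C$. Since $T_z$ is a word in $S$, every arrow $a:C\to C'$ satisfies $[a]\,[T_z|_C]=[T_z|_{C'}]\,[a]$ for $n$ large. So $D_n([T_z|_C])$ does not depend on $C\in B_n$. By (\ref{eq.displacement}), it tends to $z$ modulo $\Z^2$. Let $\rho_n(z)\in\R^2$ be its lift that is close to $z$. Then $\rho_n(z)\to z$. For fixed $z,z'\in\cO^2$ and $n$ large,
\begin{equation}\label{eq.rho}
\rho_n(z+z')=\rho_n(z)+\rho_n(z')\;,\quad\text{and}\quad\rho_n(z)=z\;\;\text{if}\;\;z\in\Z^2\;.
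\end{equation}

\medskip
\textbf{Step 5:} for each $\ell$ in (\ref{eq.lines}) and $n$ large, $\rho_n(\ell)$ and $\rho_n(\theta\ell)$ are linearly dependent over $\Q$.

Fix $\ell$ and write $gC$ for $g^\ell C$. The functions on $\Omega_n$ that represent $\phi_g$ and $m_{g,h}$ are almost invariant, so they are almost constant on clusters. Denote their values by $\phi_g(C)\in\R$ and $m_{g,h}(C)\in\Z$. By (\ref{eq.line-action}) and (\ref{eq.displacement}), $D_n([g^\ell|_C])$ is close to $\phi_g(C)\ell$ modulo $\Z^2$. Let $F_n(g,C)\in\R^2$ be its lift that is close to $\phi_g(C)\ell$.

Fix $g,h\in\Gamma_1$. For almost every $C\in B_n$, the second identity in (\ref{eq.defect}) gives $g(hC)=(gh)C$ and
$$[g^\ell|_{hC}]\,[h^\ell|_C]=[T_\ell|_{(gh)C}]^{\,m_{g,h}(C)}\,[(gh)^\ell|_C]\quad\text{in}\;\;\cH_n\;.$$
Apply the homomorphism $D_n$. We find that
$$F_n(g,hC)+F_n(h,C)-F_n(gh,C)-m_{g,h}(C)\,\rho_n(\ell)$$
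belongs to $\Z^2$. It tends to zero by the first identity in (\ref{eq.defect}) and because $\rho_n(\ell)\to\ell$. So we have the exact equality
\begin{equation}\label{eq.exact}
F_n(g,hC)+F_n(h,C)=F_n(gh,C)+m_{g,h}(C)\,\rho_n(\ell)
\end{equation}
for almost every $C\in B_n$. Moreover, $1C=\zeta C=C$, $F_n(1,C)=0$ and $F_n(\zeta,C)=\rho_n(\theta\ell)$ for almost every $C$.

Suppose that $\rho_n(\ell)$ and $\rho_n(\theta\ell)$ are independent over $\Q$ along a subsequence, and pass to that subsequence. Choose $\Q$-linear maps $\psi_n:\R^2\to\Q$ with
$$\psi_n(\rho_n(\ell))=0\quad\text{and}\quad\tau_n:=\psi_n(\rho_n(\theta\ell))\neq0\;.$$
Let $S_1\ni\zeta$ be a finite generating set of $\Gamma_1$. After multiplying $\psi_n$ by a positive integer, the finitely many numbers $\eta_n(s,C)=\psi_n(F_n(s,C))$, with $s\in S_1$ and $C\in B_n$, are integers. Put $\eta_n(s,C)=0$ where $F_n(s,C)$ is not defined, and extend each map $C\mapsto sC$ to a permutation of $B_n$. By (\ref{eq.exact}), $\psi_n\circ F_n$ satisfies the 1-cocycle identity for all $g,h\in\Gamma_1$, at almost every $C$. So the permutations
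$$(C,k)\mapsto(sC,k+\eta_n(s,C))$$
of $B_n\times\Z$ satisfy the assumptions of Lemma \ref{integer} for the group $\Gamma_1$. We conclude that $\tau_n=0$ for $n$ large, which is a contradiction.

\medskip
\textbf{Step 6:} end of the proof.

Take $n$ large. By (\ref{eq.rho}) and Step 5 for $\ell=(1,0)$ and $\ell=(0,1)$, there are $r,r'\in\Q$ with
$$\rho_n(\theta,0)=(r,0)\quad\text{and}\quad\rho_n(0,\theta)=(0,r')\;.$$
For $\ell=(1,1)$, Step 5 says that $(1,1)$ and $(r,r')$ are dependent. So $r=r'$. For $\ell=(1,\theta)$, we have $\theta\ell=(\theta,2)$, so that
$$\rho_n(\ell)=(1,r)\quad\text{and}\quad\rho_n(\theta\ell)=(r,2)\;.$$
These vectors are dependent as well. So $r^2=2$, which is impossible for $r\in\Q$.
\end{proof}

\begin{remark}\label{irs}
An invariant random subgroup of a free group is \textit{co-sofic} if it is a weak$^*$ limit of stabilizers of uniformly random points in finite actions. Theorem \ref{main} gives one that is not co-sofic, although the associated von Neumann algebra is Connes embeddable.

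Indeed, $\cR_2$ is generated by finitely many elements of its full group: generators of $\SL_6(\Z)$, the rotations by $\theta$ in each of the eight coordinates, and a basis of $\cA$. By ergodicity, we can add eight elements of $[\cR_2]$ whose fixed point sets are the sets on which one given coordinate lies in $[0,1/2)$. This defines an action of a finitely generated free group on $X$ whose fixed point sets $\Fix(w)$ generate the measure algebra. The elements $u_w$ and $1_{\Fix(w)}$ generate $\rL(\cR_2)$. The trace of any product of them is the measure of a finite intersection of sets $\Fix(w)$, and the same formula holds for every finite action. So if the stabilizer of a random point of $X$ were co-sofic, the approximating finite actions would give an embedding as in Definition \ref{def.sofic}.
\end{remark}

\section{A rounding theorem for property (T) groups}\label{sec.rounding}

It remains to prove the general result that was used above. Its second part is a version of Kun's theorem \cite{Ku16} for almost actions that need not be free, and we follow his greedy argument. The first part is a variant of the rounding arguments in \cite{Ku16,KT19} in which multiplication operators are allowed. We use the terminology of Section \ref{sec.boundary}.

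\begin{theorem}\label{rounding}
Let $\Gamma$ be a property (T) group with finite generating set $S$. There is a constant $K\geq1$ for which the following statements hold.
\begin{enumerate}
\item Let $\Omega_n$ be sets, and let each $s\in S$ act on $\ell^2(\Omega_n)$ by a permutation or by a unitary multiplication operator. Let $U_n\subset\Omega_n$ be non-empty finite sets with $\|w1_{U_n}-1_{U_n}\|^2=o(|U_n|)$ for every relation $w$. Then there are finite sets $U_n'\subset\Omega_n$ with
$$\partial U_n'=o(|U_n|)\quad\text{and}\quad|U_n\sd U_n'|\leq K\,\partial U_n+o(|U_n|)\;.$$
If $\Omega_n=Y_n\times Y_n$, the permutations are of the form $\sigma\times\sigma$, and $U_n$ is the graph of a partial bijection of $Y_n$, then $U_n'$ can be chosen to be such a graph as well.
\item Given an almost action of $\Gamma$ on $\Omega_n$ and subsets $E_n\subset\Omega_n$ with $|E_n|=o(|\Omega_n|)$, there is a cluster decomposition whose clusters do not meet $E_n$.
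\end{enumerate}
\end{theorem}

\begin{proof}
By property (T), there is $\kappa\in(0,1]$ such that for every unitary representation of $\Gamma$ and every vector $\xi$, the projection $\xi_0$ of $\xi$ onto the invariant vectors satisfies
$$\kappa\,\|\xi-\xi_0\|^2\leq\sum_{s\in S}\|s\xi-\xi\|^2\;.$$
Put $K=32/\kappa$.

We prove the first statement. Fix $\eps>0$ and a free ultrafilter $\omega$. It suffices to find $U_n'$, for $\omega$-almost all $n$, such that both error terms are at most a constant multiple of $\eps|U_n|$, with a constant that depends only on $|S|$. We may assume that $\eps<1$.

The free group on $S$ acts on the ultraproduct of the Hilbert spaces $\ell^2(\Omega_n)$. Every relation fixes the unit vector $\xi=(|U_n|^{-1/2}1_{U_n})_n$. Since the relations form a normal subgroup, we get a representation of $\Gamma$ on the closed span of the orbit of $\xi$. The vector $\xi_0$ lies in the closed convex hull of this orbit. Choose a convex combination $A$ of finitely many words with $\|A\xi-\xi_0\|<\eps$ and put $f_n=A1_{U_n}$. We drop the index $n$. Then $\|f\|^2\leq|U|$ and, for $\omega$-almost all $n$,
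$$\|sf-f\|\leq2\eps|U|^{1/2}\;\;\text{for all}\;\;s\in S\;,\qquad\|f-1_U\|^2\leq2\kappa^{-1}\partial U+3\eps^2|U|\;.$$
For $\lambda\in[1/2,3/4]$, put $U_\lambda=\{|f|>\lambda\}$. On $U\sd U_\lambda$ we have $|f-1_U|\geq1/4$, so
$$|U\sd U_\lambda|\leq16\,\|f-1_U\|^2\leq K\,\partial U+48\eps^2|U|\;.$$
If $s$ is a multiplication operator, then $\|s1_{U_\lambda}-1_{U_\lambda}\|^2\leq4\|sf-f\|^2\leq16\eps^2|U|$. If $s$ is a permutation, then
$$\int_{1/2}^{3/4}|sU_\lambda\sd U_\lambda|\,d\lambda\leq\int_0^\infty|sU_\lambda\sd U_\lambda|\,2\lambda\,d\lambda=\bigl\|\,s|f|^2-|f|^2\bigr\|_1\leq2\,\|f\|\,\|sf-f\|\leq4\eps|U|\;.$$
So $\partial U_\lambda\leq16\,|S|\,\eps\,|U|$ for some $\lambda$, and we take $U'=U_\lambda$.

In the situation of a graph, every $|w1_U|$ has row sums and column sums at most $1$. The same then holds for $|f|$. So $U_\lambda\subset\{|f|>1/2\}$ has at most one point in each row and in each column.

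We now prove the second statement. Enlarge $E_n$ so that each relation fixes $\Omega_n\setminus E_n$ pointwise for $n$ large. Put $\delta=1/(10K)$. The first statement applies to every sequence of non-empty subsets of $\Omega_n\setminus E_n$. So there are $\eps_n\to0$ such that for $n$ large, every non-empty $U\subset\Omega_n\setminus E_n$ with $\partial U\leq\delta|U|$ admits a set $U'$ with
$$|U\sd U'|\leq|U|/5\quad\text{and}\quad\partial U'\leq\eps_n|U|\;.$$

Fix such an $n$ and start with $R_1=\Omega_n\setminus E_n$. Given $R_j$, let $V_j\subset R_j$ be a non-empty set of minimal size with $\partial V_j\leq\delta|V_j|$. Put $C_j=V_j'\cap R_j$ and $R_{j+1}=R_j\setminus C_j$. Stop when there is no such $V_j$, and call the remaining set $R$. We have
$$\tfrac45|V_j|\leq|C_j|\leq\tfrac65|V_j|\;.$$
A subset of $C_j$ of size at most $|C_j|/2$ is contained in $R_j$ and is smaller than $V_j$. So (C2) holds by minimality.

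The sets $E_n$, $R$ and $C_j$ partition $\Omega_n$. If $i$ and $s_ni$ lie in different parts, then they are separated by $E_n$ or by $V_j'$, where $j$ is the smallest index for which $C_j$ contains one of them. Therefore
$$\partial R+\sum_j\partial C_j\leq2\,\partial E_n+2\sum_j\partial V_j'\leq4\,|S|\,|E_n|+\tfrac52\,\eps_n|\Omega_n|=o(|\Omega_n|)\;.$$
The stopping rule gives $\delta|R|\leq\partial R$, so the $C_j$ cover almost all points. Put $\eps_n'=|\Omega_n|^{-1}\sum_j\partial C_j$ and discard the $C_j$ with $\partial C_j>(\eps_n')^{1/2}|C_j|$. They contain at most $(\eps_n')^{1/2}|\Omega_n|$ points in total. The remaining $C_j$ satisfy (C1) and form the required cluster decomposition.
\end{proof}

\end{document}
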